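\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\tX}{\widetilde X}
\newcommand{\tta}{\tilde\tau}
\DeclareMathOperator{\vol}{vol}
\numberwithin{equation}{section}

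\title{\bfseries The Kodaira Dimension of a Projective Threefold\\Is a Symplectic Invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that symplectically deformation equivalent smooth complex projective threefolds have the same Kodaira dimension and the same canonical volume. Both numbers are read off from genus-zero Gromov--Witten theory. For a non-uniruled threefold, this theory determines the second cohomology of a minimal model, its canonical class $K$, and the bilinear form $K\cdot\alpha\cdot\alpha'$. No restriction is placed on the terminal singularities of the minimal model. The proof combines Iritani's blowup theorem with an explicit count of pseudoholomorphic spheres on the weighted blowups that resolve these singularities.
\end{abstract}

\medskip
\noindent\textbf{2020 Mathematics Subject Classification.}
Primary 53D45; Secondary 14E30, 14J30, 14N35.

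\noindent\textbf{Keywords.}
Kodaira dimension; symplectic deformation; minimal models; quantum cohomology.

\section{Introduction}

Koll\'ar and Ruan proved that uniruledness of a smooth projective variety depends only on its symplectic deformation class \cite{Kol98,Rua99}. By the theorem of Boucksom--Demailly--P\u{a}un--Peternell \cite{BDPP13}, so does pseudoeffectivity of the canonical class. The numerical criterion that these authors proposed for arbitrary symplectic manifolds is false, by the aspherical examples of Wu \cite{Wu26a}. Among projective varieties, however, one can ask how much more of the positivity of the canonical class is symplectic.

Call smooth projective varieties $X$ and $Y$ \emph{symplectically deformation equivalent} if some diffeomorphism $X\to Y$ pulls a K\"ahler form of $Y$ back to a form that is joined to a K\"ahler form of $X$ by a path of symplectic forms. Must $X$ and $Y$ then have the same Kodaira dimension? See \cite[\S3.3]{Cas13} and \cite[Question~1.1]{Wu26b}. We settle this question in complex dimension three.

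\begin{theorem}\label{thm:main}
Let $X$ and $Y$ be symplectically deformation equivalent smooth complex projective threefolds. Then
\[
 \kappa(X)=\kappa(Y)\qquad\text{and}\qquad \vol(K_X)=\vol(K_Y).
\]
In particular, $X$ is of general type if and only if $Y$ is.
\end{theorem}

If $K_X$ and $K_Y$ are nef, this follows from abundance, because the powers of the canonical class are topological. In general these powers change along the minimal model program, and the program passes through singular varieties, which have no Gromov--Witten theory. We recover what is needed of the end of the program from the smooth variety alone.

Call a class $\gamma\in H_2(X;\Q)$ \emph{null} if every genus-zero Gromov--Witten invariant of nonzero degree with $\gamma$ among its insertions vanishes. The null classes form a subspace $\cN(X)$. In Section~\ref{sec:form} we use quantum multiplication by the Euler field to define a symmetric bilinear form $B_X$ on the dual space $\cN(X)^*$. Theorem~\ref{thm:main} is deduced from the following description of this form.

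\begin{theorem}\label{thm:formula}
Let $X$ be a non-uniruled smooth projective threefold, and let $X_0$ be a $\Q$-factorial terminal minimal model of $X$. Then $B_X$ is defined, and there is an isomorphism
\[
 \cN(X)^*\simeq H^2(X_0;\Q)
\]
with the following properties:
\begin{enumerate}
 \item the restriction of $K_X$ to $\cN(X)$ corresponds to $K_{X_0}$;
 \item $B_X(\alpha,\alpha')=K_{X_0}\cdot\alpha\cdot\alpha'$ for all $\alpha,\alpha'\in H^2(X_0;\Q)$.
\end{enumerate}
In particular, $\vol(K_X)=B_X(K_X,K_X)$.
\end{theorem}

\noindent\textbf{The argument.}
We first show that the pair $(\cN(X)^*,B_X)$ is a birational invariant, using Iritani's decomposition of the quantum cohomology of a blowup \cite{Iri23}. It can therefore be computed on a convenient resolution of $X_0$. There, nefness of $K_{X_0}$ and positivity of the discrepancies show that a curve class is null whenever it can be moved off the exceptional divisors. The same argument computes $B_X$.

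The main step is the converse: Gromov--Witten invariants must detect every exceptional divisor. This is not visible from the rational curves on the divisor, all of which may pass through a singular point of the threefold on which it is contracted. We use J.~A.~Chen's resolution by weighted blowups of minimal discrepancy \cite{Che16}. For a generic almost complex structure, the spheres of anticanonical degree one on such a blowup avoid its singular points. Their number is then unchanged when the equations are replaced by general ones, and the toric mirror theorem shows that it is a nonzero ratio of factorials.

For surfaces, the Kodaira dimension is even an invariant of the smooth structure \cite{FM97}; for threefolds it is not \cite{Ras06}. Ruan initiated the symplectic study of extremal rays on smooth threefolds \cite{Rua93}, and Voisin \cite{Voi08} and Tian \cite{Tia12} treated rational connectedness in this dimension. The closest earlier work on our question is \cite{Wu26b}. It gives partial answers, including the case in which both threefolds are obtained from smooth threefolds with nef canonical class by blowing up points.

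Three ideas are borrowed. Extracting birational invariants from Iritani's theorem and the Euler field is due to Katzarkov--Kontsevich--Pantev--Yu \cite{KKPY25}. Our treatment of null classes is modelled on that of the point class by Hu--Li--Ruan \cite{HLR08}. The use of discrepancies to bound the indices of pseudoholomorphic curves appears in the work of McLean \cite{McL16}.

Section~\ref{sec:form} defines $B_X$ and proves its birational invariance. Section~\ref{sec:spheres} counts spheres on a weighted blowup. Section~\ref{sec:minimal} computes on a resolution of the minimal model and proves both theorems. Section~\ref{sec:scope} gives a further consequence and explains where the dimension is used.

\section{A bilinear form from quantum cohomology}\label{sec:form}

\subsection{Conventions}

We use only even cohomology, with rational coefficients, and take curve classes modulo torsion. On a threefold we identify $H_2$ with $H^4$. We write $\pt\in H^6$ for the point class, $(\,\cdot\,,\,\cdot\,)$ for the Poincar\'e pairing, and $\langle\cdots\rangle_\beta$ for genus-zero Gromov--Witten invariants. The algebraic and symplectic definitions of these invariants agree \cite{LT99,Sie99}. We use two standard facts about them on a smooth projective threefold; see \cite[Chapters~3, 6 and~7]{MS12}.

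\begin{itemize}
\item[(G1)] Let $J$ be tamed by a K\"ahler form and let $\gamma$ be a smooth cycle. If no $J$-holomorphic stable map of genus zero and class $\beta$ meets $\gamma$, then all invariants of class $\beta$ with an insertion $\gamma$ vanish, descendants included. If $c_1(\beta)=1$, if $\gamma$ is a $2$-cycle, and if the stable maps meeting $\gamma$ are regular simple spheres with evaluation map transverse to $\gamma$, then $\langle\gamma\rangle_\beta$ is their signed number.
\item[(G2)] Let $O$ be an open set, and let $J$ be generic among the tame structures that agree with the complex structure outside $O$. Then the simple spheres of class $\beta$ meeting $O$ are regular and form a manifold of real dimension $2c_1(\beta)$. Their evaluation maps are transverse to any countable family of smooth maps given in advance.
\end{itemize}

In the situation of (G2), a simple sphere meeting a given $2$-cycle in $O$ has $c_1\ge1$.

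\subsection{Null classes and their lifts}

Let $X$ be a non-uniruled smooth projective threefold. Choose a homogeneous basis $\phi_0=1,\phi_1,\dots$ of its cohomology and put $\tau=\sum\tau^a\phi_a$. The big quantum product is given by
\[
 (\alpha*\alpha',\alpha'')=\sum_{\beta,k}\frac{Q^\beta}{k!}
 \langle\alpha,\alpha',\alpha'',\underbrace{\tau,\dots,\tau}_{k}\rangle_\beta .
\]
Let $\beta$ range over the monoid generated by the classes that carry a nonzero invariant. Set $\deg Q^\beta=2c_1(\beta)$ and $\deg\tau^a=2-\deg\phi_a$, and let $R_X$ be the ring of finite sums of homogeneous formal series in $Q$ and $\tau$ over $\C$. The monoid consists of effective classes, so $R_X$ is an integral domain. Let $\F_X$ be the fraction field of $R_X/(\tau^0)$.

No rational curve passes through a very general point of $X$. Hence $1*\pt=\pt$, and $\alpha*\pt=0$ for $\alpha\in H^{\ge2}(X)$. By the string and divisor equations, a class $\gamma\in H^4(X)$ is null if and only if
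\begin{equation}\label{eq:null}
 \alpha*\gamma\ \text{ is a multiple of }\pt\quad\text{for every }\alpha\in H^{\ge2}(X).
\end{equation}

Put $\tau^0=0$. Quantum multiplication by the Euler field
\[
 \mathfrak e=c_1(X)+\sum_a\bigl(1-\tfrac12\deg\phi_a\bigr)\tau^a\phi_a
\]
is self-adjoint and annihilates $\pt$. It therefore induces a self-adjoint operator $\cU$ on
\[
 M_X=(\pt^\perp/\pt)\otimes\F_X=\bigl(H^2(X)\oplus H^4(X)\bigr)\otimes\F_X .
\]
A \emph{lift} of $a\in\cN(X)^*$ is an element $s\in M_X$ such that
\[
 (s,\gamma)=a(\gamma)\quad\text{for all }\gamma\in\cN(X),\qquad\qquad \cU s\in\cN(X)\otimes\F_X .
\]
We say that $B_X$ is \emph{defined} if every $a$ has a lift. In that case we set
\begin{equation}\label{eq:B}
 B_X(a,a')=-(\cU s,s'),
\end{equation}
where $s$ and $s'$ are lifts of $a$ and $a'$.

\begin{lemma}\label{lem:well}
The form \eqref{eq:B} is symmetric and independent of the lifts. The space $\cN(X)$, the existence of lifts, and the form $B_X$ are preserved by symplectic deformation equivalence.
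\end{lemma}

\begin{proof}
Symmetry follows from the self-adjointness of $\cU$. Two lifts of $a'$ differ by an element orthogonal to $\cN(X)$, while $\cU s\in\cN(X)\otimes\F_X$. Thus \eqref{eq:B} does not depend on $s'$, and by symmetry it does not depend on $s$. All the definitions involve only the cohomology ring, the first Chern class, and the Gromov--Witten invariants.
\end{proof}

A lift is a solution of a finite linear system. Its existence and the value of \eqref{eq:B} are therefore unaffected by enlarging the field $\F_X$.

\subsection{Invariance under blowing up}

Let $\varphi:\tX\to X$ be the blowup of a point or a connected smooth curve $Z$. Let $\ell$ be the codimension of $Z$ and $E$ the exceptional divisor. Write the Novikov monomials of $\tX$ as $Q^{\varphi_*\beta}q^{-E\cdot\beta}$, denote its quantum parameter by $\tta$, and set
\[
 \cS=\C((q^{-1/(2\ell-2)}))[[Q,\tta]],
\]
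completed in the graded sense.

The quantum $D$-module $\operatorname{QDM}(X)$ is the cohomology of $X$ with its quantum connection. In the direction $\partial/\partial\tau^a$ this connection is $\partial_a+z^{-1}\phi_a*$. For $\xi\in H^2$, in the direction $\xi Q\partial_Q$, it is $\xi Q\partial_Q+z^{-1}\xi*$. In the direction $\partial_z$ its leading term is $-z^{-2}\mathfrak e\,*$.

\begin{theorem}[Iritani {\cite[Theorem~5.18]{Iri23}}]\label{thm:iritani}
There are formal maps $\tau(\tta)$, with values in $H^*(X)$, and $\varsigma_j(\tta)$, with values in $H^*(Z)$, and an isomorphism
\[
 \Psi:\operatorname{QDM}(\tX)\longrightarrow\tau^*\operatorname{QDM}(X)\oplus\bigoplus_{j=0}^{\ell-2}\varsigma_j^*\operatorname{QDM}(Z)
\]
over $\C[z]((q^{-1/(2\ell-2)}))[[Q,\tta]]$, with the following properties.
\begin{enumerate}
\item The map $\Psi$ intertwines the connections and the pairings.
\item The map $\tta\mapsto(\tau,\varsigma_0,\dots,\varsigma_{\ell-2})$ is an invertible formal change of variables.
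\item At $Q=\tta=0$, the map $\tau$ takes a value $\tau^\circ\in q^{-1}H^{\ge4}(X;\C)[q^{-1}]$, and the leading term of $\varsigma_j$ is a nonzero multiple of $q^{1/(\ell-1)}\cdot1$. Moreover, the first component of $\Psi(\varphi^*\alpha)$ is then $\alpha$ plus negative powers of $q$.
\end{enumerate}
\end{theorem}

All these maps preserve parity, and we keep only their even parts. Both $R_{\tX}$ and $R_X$ embed in $\cS$. For $R_X$, note that $\tau-\tau^\circ$ is part of a coordinate system by (2), and that translation by $\tau^\circ$ is undone by setting $q^{-1}=0$.

\begin{proposition}\label{prop:blowup}
We have $\cN(\tX)=\varphi^*\cN(X)$. The form $B_{\tX}$ is defined if and only if $B_X$ is, and then the two forms agree.
\end{proposition}

\begin{proof}
A null class on $\tX$ has zero intersection with $E$. If $Z$ is a curve, this follows by counting the fibers of $E$ that meet the class. If $Z$ is a point, count the lines of $E\simeq\PP^2$ that meet both the class and a cycle dual to $E^2$. Hence every null class on $\tX$ has the form $\varphi^*\gamma$.

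Let $a\in H^4(X)\oplus H^6(X)$. We claim that
\begin{equation}\label{eq:initial}
 \Psi(\varphi^*a)=(a,0)\qquad\text{at }Q=\tta=0 .
\end{equation}
The class $a$ is dual to a cycle disjoint from $Z$, and at $Q=0$ only curves contracted by $\varphi$ contribute. Thus $E*\varphi^*a=0$, so $\varphi^*a$ is flat in the direction $q\partial_q$. The first component $v$ of its image consequently satisfies
\[
 q\partial_qv+z^{-1}(q\partial_q\tau^\circ)\smile v=0 .
\]
Since $\tau^\circ\smile a=0$, so does $v-a$. This difference contains only negative powers of $q$, and inspection of its highest power shows that it vanishes. In the equation for any other component, the connection matrix has as leading term a nonzero scalar multiple of $z^{-1}q^{1/(\ell-1)}$. Inspection of the highest power of $q$ shows that this component vanishes. This proves \eqref{eq:initial}.

Fix an ample class $\omega$ on $X$ and put $\theta=\omega Q\partial_Q+\sum\tta^a\partial/\partial\tta^a$. Expand all series into eigenvectors of $\theta$, and call the eigenvalue the weight. The part of weight zero is the value at $Q=\tta=0$. On both sides of $\Psi$,
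\[
 \nabla_\theta-z^{-1}\tta^0=\theta+z^{-1}(A_0+A_1+\cdots),
\]
where $A_k$ has weight $k$ and is independent of $z$. The operator $A_0$ is cup product with the pullback of $\omega$, so it is nilpotent. If $v=\sum v_k$ is annihilated by the displayed operator, then
\[
 (k+z^{-1}A_0)v_k=-z^{-1}\sum_{j\ge1}A_jv_{k-j}.
\]
When $v_0$ is independent of $z$, induction shows that each $v_k$ with $k\ge1$ contains only negative powers of $z$. We obtain the following rigidity statement, which also holds modulo any constant invariant line:
\begin{equation}\label{eq:rigid}
 \text{if $v_0$ is independent of $z$ and $v$ has no negative powers of $z$, then $v=v_0$.}
\end{equation}

The point class of $\tX$ is annihilated by $\nabla_\theta-z^{-1}\tta^0$. Hence \eqref{eq:initial} and \eqref{eq:rigid} give $\Psi(\pt)=(\pt,0)$. Applying the same operator to $(\pt,0)$ gives $\theta\tau^0=\tta^0$, that is, $\tau^0=\tta^0$. From now on we set this variable equal to zero and work modulo $\pt$.

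Let $\gamma\in H^4(X)$. If $\varphi^*\gamma$ is null, it is flat by \eqref{eq:null}, and we apply \eqref{eq:rigid} to $\Psi(\varphi^*\gamma)$. If $\gamma$ is null, then $(\gamma,0)$ is flat, and we apply \eqref{eq:rigid} to $\Psi^{-1}(\gamma,0)$. In either case \eqref{eq:initial} yields
\begin{equation}\label{eq:gamma}
 \Psi(\varphi^*\gamma)\equiv(\gamma,0)\pmod{\pt}.
\end{equation}
Thus, in either case, both $\varphi^*\gamma$ and $\gamma$ are flat modulo $\pt$ in all the remaining $\tta$-directions. By Theorem~\ref{thm:iritani}(2), this is condition \eqref{eq:null} on $\tX$ and on $X$, respectively. So both classes are null, and $\cN(\tX)=\varphi^*\cN(X)$.

Finally set $z=0$. Then $\Psi$ becomes an isometry intertwining multiplication by the Euler fields. Over the fraction field of $\cS/(\tta^0)$ it induces an orthogonal decomposition $M_{\tX}\simeq M_X\oplus M'$ preserved by $\cU$. By \eqref{eq:gamma}, the null classes correspond to $\cN(X)\oplus0$. If $s$ is a lift on $X$, then $(s,0)$ is a lift on $\tX$. Conversely, the first component of a lift on $\tX$ is a lift on $X$. Using the lifts $(s,0)$ in \eqref{eq:B} gives $B_{\tX}=B_X$.
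\end{proof}

Since $K_{\tX}\cdot\varphi^*\gamma=K_X\cdot\gamma$, the weak factorization theorem \cite{AKMW02} gives the following.

\begin{corollary}\label{cor:birational}
The space $\cN(X)^*$, its element $K_X|_{\cN(X)}$, the existence of $B_X$, and the form $B_X$ are birational invariants of non-uniruled smooth projective threefolds.
\end{corollary}

\section{Spheres on a weighted blowup}\label{sec:spheres}

\subsection{The resolution and the counting formula}

We use the main theorem of \cite{Che16}, together with the explicit description of the contractions in its proof.

\begin{theorem}[J.~A.~Chen]\label{thm:chen}
Every projective terminal threefold $X_0$ has a resolution
\[
 X'=V_N\longrightarrow V_{N-1}\longrightarrow\cdots\longrightarrow V_0=X_0
\]
in which all the $V_i$ are projective and terminal. Each map $V_i\to V_{i-1}$ contracts a prime divisor to a singular point, with discrepancy $1/r$, where $r$ is the index of that point. Analytically near the point, the map is a weighted blowup of a complete intersection in a cyclic quotient of affine space.
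\end{theorem}

Fix one step, write it as $V=V_i\to W=V_{i-1}$, and let $D$ be its exceptional divisor. The last assertion of the theorem means the following. Near the point, $W$ is given by $c$ semi-invariant equations
\[
 f_1=\dots=f_c=0\qquad\text{in}\quad A=\C^m/\mu_r,\qquad m=c+3.
\]
The group acts diagonally, and it acts freely on the cover of $W$ away from the origin. There is a primitive vector $w=\frac1r(w_1,\dots,w_m)$ in the toric lattice of $A$, with positive integers $w_k$, and $V$ is the strict transform of $W$ in the toric blowup $A_1\to A$ along $w$. Let $\cD$ be the exceptional divisor of $A_1$, and let $d_j$ be the order of $f_j$ for the weights $w_1,\dots,w_m$. The initial forms of the $f_j$ define $D=V\cap\cD$ as a reduced complete intersection. By adjunction, the condition on the discrepancy reads
\begin{equation}\label{eq:discrepancy}
 \sum_kw_k-\sum_jd_j-r=1 .
\end{equation}

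Let $\Sigma\subset A_1$ be the union of the toric strata of codimension at least two. We may assume that
\begin{equation}\label{eq:strata}
 \dim(V\cap\Sigma)\le1 .
\end{equation}
Indeed, if a coordinate $x_k$ vanishes on $D$, it lies in the ideal of the initial forms. After recombining the equations, one of them has initial form $x_k$, and we use it to eliminate $x_k$; this preserves \eqref{eq:discrepancy}. So we may suppose that no coordinate vanishes on $D$. Next, add to each coordinate a general semi-invariant function of high order, which does not change the blowup. Because the action is free away from the origin, these functions have no other common zero on the cover of $W$. Any two of the new coordinates therefore cut $W$ in dimension at most one.

Let $E_j\subset X'$ be the strict transform of the divisor contracted by $V_j\to V_{j-1}$. Call a curve class on $X'$ \emph{contracted} if it has degree zero on the pullback of an ample divisor of $W$.

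\begin{proposition}\label{prop:count}
Let $\gamma\in H_2(X';\Q)$ satisfy $\gamma\cdot E_j=0$ for all $j>i$. Then
\begin{equation}\label{eq:count}
 \sum_\beta\langle\gamma\rangle_\beta
 =(-1)^{r-1}\,\frac{(r-1)!\;d_1!\cdots d_c!}{w_1!\cdots w_m!}\;(\gamma\cdot E_i),
\end{equation}
where $\beta$ ranges over the contracted classes of degree one on the pullback of $-K_V$. Only finitely many terms are nonzero.
\end{proposition}

The proof occupies the rest of this section. If $F$ is a compact divisor in a complex threefold $U$, then $H_2(U,U\setminus F)\simeq H^4(F)$. It follows that a class in $H_2(U)$ having zero intersection with each component of $F$ is represented by a cycle in $U\setminus F$. We use this observation repeatedly.

In particular, if $\gamma\cdot E_i=0$, then $\gamma$ can be moved off the exceptional locus of $X'\to W$, and every term of \eqref{eq:count} vanishes. By linearity, it suffices to treat a single class $\gamma$ with $\gamma\cdot E_i\neq0$.

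We also need to keep perturbed curves near the exceptional divisor.

\begin{lemma}\label{lem:confine}
Let $p:U\to G$ be a morphism of projective varieties with $U$ smooth. Let $H\subset G$ be an ample divisor and $\rho$ a continuous plurisubharmonic exhaustion of $G\setminus H$. Suppose that $J$ agrees with the complex structure outside an open set $O$ whose closure lies in $\{\rho\circ p<\rho_0\}$. Then every connected compact $J$-holomorphic curve that meets $O$ and has degree zero on $p^*H$ lies in $\{\rho\circ p\le\rho_0\}$.
\end{lemma}

\begin{proof}
A component that misses $O$ is algebraic, so it has nonnegative degree. A component that meets $O$ is not contained in $p^{-1}(H)$ and meets it positively. All components therefore have degree zero. Those of the first kind are contracted by $p$. Those of the second kind miss $p^{-1}(H)$, and they satisfy the required bound by the maximum principle. The lemma follows from connectedness.
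\end{proof}

\subsection{Spheres of degree one}

Put $\rho=\sum|x_k|^2$, regarded as a function on $A$ and on its modifications. Fix a small $\rho_0>0$ such that the $f_j$ converge on a neighborhood of $\{\rho\le\rho_0\}$ and $W$ has no other singular point there.

Compactify $A$ to $\overline A=\PP^m/\mu_r$, with hyperplane at infinity $H$, and let $\overline A_1$ be the corresponding compactification of $A_1$. Embed $\overline A_1$ in a projective space by a multiple of the ample class $bH-\cD$, where $b\gg0$. For a compact curve $u$ in $A_1$, define
\[
 \deg u=-\tfrac1r\,\cD\cdot u .
\]
This is a fixed positive multiple of the Fubini--Study area of $u$. For curves in $V$ it equals $-K_V\cdot u$.

By the negativity lemma, some integral combination of curves in the exceptional fiber of $X'\to W$ has zero intersection with all $E_j$, $j>i$, and nonzero intersection with $E_i$. Represent it by a smooth $2$-cycle $\gamma$ in $V^{\reg}\setminus\Sigma$, as close to $D$ as we wish; this is possible by \eqref{eq:strata}.

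Let $O$ be a small neighborhood of $\gamma$ whose closure lies in $V^{\reg}\setminus\Sigma$. Choose a small generic perturbation $J$ of the complex structure, supported in $O$. It is tamed by the Fubini--Study form and by a K\"ahler form of $X'$. It also extends to a tame structure on the ambient projective space, so Gromov compactness applies to curves in $V$.

Call a nonconstant $J$-holomorphic stable map of genus zero to $V\cap\{\rho\le\rho_0\}$ \emph{short} if it meets $\gamma$ and has degree at most one.

\begin{lemma}\label{lem:short}
There are finitely many short maps. Each is a regular simple sphere of degree one in $V^{\reg}\setminus\Sigma$, with evaluation map transverse to $\gamma$. Their signed number $n_\gamma$ is the left-hand side of \eqref{eq:count}.
\end{lemma}

\begin{proof}
Some nonconstant component of a short map meets $\gamma$. Let $u$ be its underlying simple sphere. Since $u$ is holomorphic near the singular points of $V$, it lifts to a sphere $u'$ in $X'$. As $V$ is terminal, there are numbers $a_j>0$ such that
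\[
 c_1(u')=\deg u-\sum_{j>i}a_j\,E_j\cdot u' .
\]
Each $E_j\cdot u'$ is nonnegative, and $c_1(u')\ge1$ by (G2). On the other hand, every nonconstant component has positive degree, and the total degree is at most one. Hence $\deg u=1$, the sphere $u'$ misses all the $E_j$ with $j>i$, and $u$ is the whole map.

The short maps are thus regular and isolated, and Gromov compactness shows that there are finitely many. By \eqref{eq:strata} and (G2) they miss $\Sigma$.

Apply Lemma~\ref{lem:confine} to $X'\to W$, with an exhaustion of an affine neighborhood of the singular point that vanishes only at that point. If $O$ was chosen close enough to $D$, then every stable map to $X'$ that meets $\gamma$ and has one of the classes in \eqref{eq:count} projects to a short map. Since $X'\to V$ is an isomorphism over $V^{\reg}$, it is that short map. Now (G1) gives the last assertion.
\end{proof}

\subsection{Passing to a toric complete intersection}

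Let $\Pi_j$ be the set of monomials that have the same character as $f_j$, weighted order at least $d_j$, and ordinary degree at most $R$. Let $g_j$ be a general linear combination of these monomials. By taking $R$ large, we can make $g=(g_j)$ uniformly as close as we wish to $f=(f_j)$ on a neighborhood of $\{\rho\le\rho_0\}$. Define $V_g\subset A_1$ by the equations $g_j$, each divided by its order along $\cD$. These divided equations converge to those of $V$ as $g\to f$.

Near a compact subset of $V^{\reg}\setminus\Sigma$, the variety $V_g$ is a small smooth deformation of $V$. We may therefore choose cycles $\gamma_g$, open sets $O_g$, and structures $J_g$ on $V_g$ that converge to $\gamma$, $O$, and $J$, with $J_g$ equal to the complex structure outside $O_g$. Short maps to $V_g$ are defined as before.

\begin{lemma}\label{lem:deform}
If $g$ is close enough to $f$, then the short maps to $V_g$ are regular simple spheres of degree one. They lie in $V_g^{\reg}\setminus\Sigma$, their evaluation maps are transverse to $\gamma_g$, and their signed number is $n_\gamma$.
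\end{lemma}

\begin{proof}
Extend the structures $J_g$ to a convergent family of tame structures on the ambient projective space. As $g\to f$, any sequence of short maps to $V_g$ has a subsequence converging to a short map to $V$. By Lemma~\ref{lem:short}, the limit is one of finitely many regular spheres in $V^{\reg}\setminus\Sigma$. By the implicit function theorem, each of these has exactly one nearby deformation meeting $\gamma_g$, and the deformation has the same sign.
\end{proof}

Fix such a $g$. Choose a smooth projective toric variety $T\to\overline A_1$ whose fan also refines the normal fans of the Newton polytopes of the sets $\Pi_j$. Each $\Pi_j$ then generates a line bundle $L_j$ on $T$. By Bertini's theorem the $g_j$ cut out a smooth complete intersection $\iota:Y\hookrightarrow T$. The map $Y\to\overline A_1$ identifies the part of $Y$ over $A_1\setminus\Sigma$ with $V_g\setminus\Sigma$. Hence $\gamma_g$ and $J_g$ lift to $Y$. The lift of $J_g$ is tamed by the pullback of the Fubini--Study form plus a small K\"ahler form.

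For a ray generator $v$ of the fan of $T$, let $D_v$ be its divisor. The rays include $w$ and the coordinate vectors $e_1,\dots,e_m$. The relation $\sum w_ke_k-rw=0$ defines a class $\beta_w\in H_2(T;\Z)$ with
\[
 D_{e_k}\cdot\beta_w=w_k,\qquad D_w\cdot\beta_w=-r,\qquad D_v\cdot\beta_w=0\ \text{ otherwise}.
\]
By convexity of support functions, $\beta_w$ is nonnegative on nef divisors, so it lies in the cone of curves. Moreover,
\[
 H\cdot\beta_w=0,\qquad \deg\beta_w=1,\qquad L_j\cdot\beta_w=d_j .
\]
The last equality holds because the least order of a monomial of $\Pi_j$ is $0$ along each $D_{e_k}$ and $d_j/r$ along $D_w$.

\begin{lemma}\label{lem:Y}
Let $\beta\ne0$ be an effective class on $Y$ such that $\beta_w-\iota_*\beta$ lies in the cone of curves of $T$. If $\iota_*\beta\ne\beta_w$, then all invariants of class $\beta$ with an insertion $\gamma_g$ vanish. Furthermore,
\[
 \sum_{\iota_*\beta=\beta_w}\langle\gamma_g\rangle^Y_\beta=n_\gamma .
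\]
\end{lemma}

\begin{proof}
The pullbacks of $H$ and $bH-\cD$ are nef, so $H\cdot\beta=0$ and $\deg\beta\le1$. By Lemma~\ref{lem:confine}, applied to $Y\to\overline A$, a stable map of class $\beta$ that meets $\gamma_g$ projects to a short map to $V_g$. The latter misses $\Sigma$, so the two maps coincide.

Such a sphere meets no toric divisors other than $D_w$ and the $D_{e_k}$, and it has degree $-r$ on $D_w$. The linear relations among toric divisors then force its class in $T$ to be $\beta_w$. Both assertions follow from (G1) and Lemma~\ref{lem:deform}.
\end{proof}

\subsection{Evaluation of the count}

Consider the series
\[
 I(z)=z\sum_{\beta}Q^\beta\;\iota^*\!\left(
 \prod_v\frac{\prod_{k\le0}(D_v+kz)}{\prod_{k\le D_v\cdot\beta}(D_v+kz)}
 \;\prod_{j=1}^c\prod_{k=1}^{L_j\cdot\beta}(L_j+kz)\right),
\]
summed over the integral classes in the cone of curves of $T$. The mirror theorem for complete intersections of nef divisors in smooth projective toric varieties says that $I(-z)$ lies on the Givental cone of $Y$ \cite{CG07,Coa14,CCIT19}. No positivity of $c_1(Y)$ is required. Explicitly, if $\mathbf t(-z)$ denotes the part of $I(z)-z$ with nonnegative powers of $z$, then
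\begin{equation}\label{eq:cone}
 I(z)=z+\mathbf t(-z)+\sum_{k,\beta,a}\frac{Q^{\iota_*\beta}}{k!}
 \Bigl\langle\underbrace{\mathbf t(\psi),\dots,\mathbf t(\psi)}_{k},\frac{\phi_a}{z-\psi}\Bigr\rangle^Y_\beta\,\phi^a .
\end{equation}
Here $(\phi_a)$ and $(\phi^a)$ are dual bases of the cohomology of $Y$, and every term of $\mathbf t$ has nonzero degree in $Q$.

\begin{proof}[Proof of Proposition~\ref{prop:count}]
Pair \eqref{eq:cone} with $\gamma_g\in H^4(Y)$ and compare the coefficients of $z^{-1}Q^{\beta_w}$. Only classes of degree zero on $H$ take part.

A nonzero such class is negative on some $D_v$. Otherwise it would give a nonnegative relation among ray generators that all lie in one cone of the fan of $\overline A$. The corresponding term of $I$ is therefore divisible by some $\iota^*D_v$, and the relevant terms of $\mathbf t$ have no component in $H^0(Y)$.

It follows that the terms with $\beta=0$ on the right of \eqref{eq:cone} contribute nothing. Indeed, they involve the cup product of $\gamma_g$ with at least two classes of positive degree. By Lemma~\ref{lem:Y}, the remaining terms contribute only when $\iota_*\beta=\beta_w$, which forces $k=0$. The coefficient on the right is thus $n_\gamma$.

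On the left, the coefficient of $Q^{\beta_w}$ is the restriction to $Y$ of
\[
 z\,\frac{D_w(D_w-z)\cdots(D_w-(r-1)z)\;\prod_j\prod_{k=1}^{d_j}(L_j+kz)}
 {\prod_{l}\prod_{k=1}^{w_l}(D_{e_l}+kz)} .
\]
Its component in $H^2$ is
\[
 (-1)^{r-1}\frac{(r-1)!\prod_jd_j!}{\prod_lw_l!}\;z^{\,r+\sum d_j-\sum w_l}\,D_w ,
\]
and the exponent of $z$ is $-1$ by \eqref{eq:discrepancy}. Since $\gamma_g\cdot D_w=\gamma\cdot E_i$, Lemma~\ref{lem:short} completes the proof.
\end{proof}

\begin{remark}[Two direct checks]
For the singularity $xy=h(z,t)$, with $h$ a general binary form of degree $k$ and weights $(a,k-a,1,1)$, the coefficient in \eqref{eq:count} is $\binom ka$. A sphere of degree one through a general point of $D$ is indeed determined by distributing the $k$ linear factors of $h$ between $x$ and $y$. For the point $\frac12(1,1,1)$, the coefficient is $-1$. Here the lines through a point of $D\simeq\PP^2$ form a projective line, over which the obstruction bundle is $\mathcal O(-1)$.
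\end{remark}

\section{The minimal model and the main theorems}\label{sec:minimal}

\subsection{Computation on the resolution}

Let $X_0$ be a $\Q$-factorial terminal projective threefold with nef canonical class. Let $\pi:X'\to X_0$ be the resolution of Theorem~\ref{thm:chen}. Its exceptional locus $E=E_1\cup\dots\cup E_N$ is mapped to finitely many points, and
\[
 K_{X'}=P+\sum a_iE_i,\qquad P=\pi^*K_{X_0},\qquad a_i>0 .
\]
Because $X_0$ is $\Q$-factorial with rational singularities, \cite[\S12.1]{KM92} gives
\begin{equation}\label{eq:H2}
 H^2(X';\Q)=\pi^*H^2(X_0;\Q)\oplus\bigoplus_i\Q E_i .
\end{equation}

\begin{proposition}\label{prop:minimal}
The null classes of $X'$ are
\[
 \cN(X')=\{\gamma:\gamma\cdot E_i=0\text{ for all }i\}.
\]
Every $\alpha\in\pi^*H^2(X_0;\Q)$ is a lift of its restriction to $\cN(X')$, and $\cU\alpha=-P\smile\alpha$.
\end{proposition}

\begin{proof}
Suppose that $\gamma\cdot E_i\ne0$ for some $i$, and take the largest such $i$. Then the right-hand side of \eqref{eq:count} is nonzero, so $\gamma$ is not null.

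For the remaining assertions, fix a class $\beta\ne0$. Let $O$ be the complement of a small closed neighborhood of $E$ that contains no compact curves outside $E$. Let $J$ be a generic perturbation of the complex structure supported in $O$. Choose it so small that, by Gromov compactness, every $J$-holomorphic sphere of area at most that of $\beta$ is homologous to an effective algebraic curve.

Consider a nonconstant component of a stable map of class $\beta$ that is not contained in $E$, and let $u$ be its underlying simple sphere. Then $u$ meets $O$, so $c_1(u)\ge0$ by (G2). On the other hand,
\[
 c_1(u)=-P\cdot u-\sum a_i\,E_i\cdot u,\qquad P\cdot u\ge0,\qquad E_i\cdot u\ge0 .
\]
Consequently
\begin{equation}\label{eq:rigid-spheres}
 c_1(u)=0\qquad\text{and}\qquad u\cap E=\emptyset .
\end{equation}

If $\gamma\cdot E_i=0$ for all $i$, represent $\gamma$ by a cycle in $O$. A simple sphere meeting this cycle has $c_1\ge1$, which \eqref{eq:rigid-spheres} excludes. By (G1), the class $\gamma$ is null.

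A class $\alpha\in\pi^*H^2(X_0;\Q)$ vanishes near $E$, so it is dual to a $4$-cycle in $O$. By \eqref{eq:rigid-spheres} and connectedness, a stable map of class $\beta$ meeting this cycle has no component in $E$, and hence $c_1(\beta)=0$. So only classes with $c_1(\beta)=0$ can contribute to $\mathfrak e*\alpha$.

For these classes, the dimension constraint allows only divisor insertions. The component of $\mathfrak e$ in $H^2$ is $c_1(X')$, so the divisor equation produces the factor $c_1(\beta)=0$. Thus $\mathfrak e*\alpha=\mathfrak e\smile\alpha$. Since $\alpha\smile E_i=0$, we obtain
\[
 \cU\alpha=c_1(X')\smile\alpha=-P\smile\alpha .
\]
This class has zero intersection with every $E_i$, so it is null, and $\alpha$ is a lift.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
By Corollary~\ref{cor:birational}, we may replace $X$ by the resolution $X'$ of $X_0$. Proposition~\ref{prop:minimal} and \eqref{eq:H2} identify
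\[
 \cN(X')^*=H^2(X';\Q)\big/\textstyle\bigoplus_i\Q E_i\simeq H^2(X_0;\Q),
\]
and this identification takes $K_{X'}$ to $K_{X_0}$. The same proposition provides the lifts and gives
\[
 B_{X'}(\alpha,\alpha')=-(\cU\pi^*\alpha,\pi^*\alpha')=K_{X_0}\cdot\alpha\cdot\alpha' .
\]
Finally, $\vol(K_X)=K_{X_0}^3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By the theorem of Koll\'ar and Ruan, $X$ is uniruled if and only if $Y$ is. In that case both have Kodaira dimension $-\infty$ and volume zero.

Otherwise both have minimal models \cite{Mor88}. By abundance for threefolds \cite{Kaw92,Kol92}, $\kappa(X)$ is the numerical dimension of the nef class $K_{X_0}$. Write $K\in\cN(X)^*$ for the restriction of $K_X$. Theorem~\ref{thm:formula} then gives
\begin{equation}\label{eq:table}
 \kappa(X)=
 \begin{cases}
 0&\text{if }K=0,\\
 1&\text{if }K\ne0\text{ and }B_X(K,\,\cdot\,)=0,\\
 2&\text{if }B_X(K,\,\cdot\,)\ne0\text{ and }B_X(K,K)=0,\\
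 3&\text{if }B_X(K,K)\ne0,
 \end{cases}
\end{equation}
together with $\vol(K_X)=B_X(K,K)$. By Lemma~\ref{lem:well}, the triple $(\cN(X)^*,K,B_X)$ is the same for $X$ and $Y$.
\end{proof}

\section{Further consequences and scope}\label{sec:scope}

\subsection{The divisors contracted by the minimal model program}

\begin{corollary}
Let $X$ be a non-uniruled smooth projective threefold. The classes of the prime divisors contracted by a minimal model program for $X$ form a basis of $\cN(X)^\perp\subset H^2(X;\Q)$. In particular, their span and their number are symplectic deformation invariants.
\end{corollary}

\begin{proof}
Under a smooth blowup, a prime divisor and its strict transform define the same element of $\cN^*$, and the exceptional divisor defines zero. A divisor contracted by $X\dashrightarrow X_0$ is either absent from $X'$ or equal to one of the $E_i$. By weak factorization and Proposition~\ref{prop:minimal}, its class lies in $\cN(X)^\perp$.

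Applying \eqref{eq:H2} to a common resolution of $X$ and $X_0$ shows that these classes are linearly independent and that there are $b_2(X)-b_2(X_0)$ of them. By Theorem~\ref{thm:formula}, this is the dimension of $\cN(X)^\perp$.
\end{proof}

\subsection{Dimensional scope}

The criterion \eqref{eq:table} involves no symplectic class. This distinguishes it from the inequality $c_1\cdot[\omega]^{n-1}>0$ of \cite[Question~5.3]{BDPP13}, which can hold on a symplectic manifold with no pseudoholomorphic spheres \cite{Wu26a}.

Our proof uses dimension three in two essential ways. First, terminal threefold singularities are isolated, so divisor classes on the minimal model are represented by cycles that avoid them, and a bilinear form on these classes suffices to determine $K_{X_0}^3$. Second, such singularities are resolved by weighted blowups of complete intersections satisfying \eqref{eq:discrepancy}. Neither property is available in higher dimension. We do not settle the invariance of the Kodaira dimension in complex dimension four or more.

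\end{document}
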